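\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mm}{\mathrm{m}}
\newcommand{\opL}{\mathcal{L}}
\newcommand{\opH}{\mathcal{H}}
\newcommand{\opA}{\mathcal{A}}
\newcommand{\Kern}{\mathcal{K}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\Max}{\mathcal{M}}
\newcommand{\doub}{\mathcal{D}}
\newcommand{\chr}{\mathbf{1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\mathrm{dist}}
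\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Grushin operators with arbitrary coefficients]{Optimal multiplier theorems for Grushin operators with arbitrary coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\opL=-\Delta_x-V(x)\Delta_y$ on $\RR^{n_1}\times\RR^{n_2}$, where $V$ is any nonnegative locally integrable function. We prove that an $L^\infty$ Sobolev condition of Mihlin--H\"ormander type, of order $s>(n_1+n_2)/2$, makes $\mm(\opL)$ bounded on $L^p$ for $1<p<\infty$, and of weak type $(1,1)$ if $n_1=1$. The constants do not depend on $V$. Under a doubling condition on the averages of $V$ we obtain, in all dimensions, the weak type bound with an $L^2$ Sobolev condition of the same order, and the sharp range of $L^1$ boundedness of Bochner--Riesz means. Examples in the plane show that neither the $L^2$ condition nor the $L^1$ bounds extend to arbitrary $V$.
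\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}
Let $\opL$ be a nonnegative self-adjoint operator on an $L^2$ space. A multiplier theorem of Mihlin--H\"ormander type for $\opL$ asserts that $\mm(\opL)$ is bounded on other Lebesgue spaces as soon as
\[
\|\mm\|_{q,s}:=\sup_{t>0}\|\mm(t\cdot)\,\eta\|_{L^q_s}<\infty
\]
for suitable $q$ and $s$. Here $L^q_s$ is the $L^q$ Sobolev space of order $s$ on $\RR$, and $\eta\in C_c^\infty((0,\infty))$ is fixed and nonzero. For the Laplacian on $\RR^n$ one can take $q=2$ and $s>n/2$, and $n/2$ cannot be lowered even if $q=\infty$.

This paper deals with the Grushin operators
\begin{equation}\label{eq:L}
\opL=\opL_V=-\Delta_x-V(x)\Delta_y\quad\text{on }\RR^n=\RR^{n_1}_x\times\RR^{n_2}_y,\qquad 0\le V\in L^1_\loc(\RR^{n_1}),
\end{equation}
where $n_1,n_2\ge1$. They are defined by closing the form $\int|\nabla_xf|^2+V|\nabla_yf|^2$ on $C_c^\infty(\RR^n)$. As $\opL$ is injective, the value $\mm(0)$ is irrelevant. All multipliers are taken to be continuous on $(0,\infty)$.

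Suppose that $V$ is comparable to $|x|^d$ for $|x|\le1$ and to $|x|^D$ for $|x|\ge1$. Robinson and Sikora \cite{RS} proved a multiplier theorem for this class with $q=\infty$ and $s$ larger than half the homogeneous dimension, which grows with $d$ and $D$. The Euclidean condition $q=2$, $s>n/2$ was then reached for $V=|x|^2$ \cite{MS,MM} and, under restrictions on the dimensions, for $V=\sum_j|x_j|$ \cite{CS} and for certain sums of perturbed powers \cite{DM0}. Dall'Ara and Martini \cite{DM1} asked whether $n/2$ is the threshold for the whole class of \cite{RS}. They proved this, with $q=\infty$, when $n_1=n_2=1$, $V$ is continuous and $C^1$ off the origin, and
\begin{equation}\label{eq:DM}
V(-x)\simeq V(x)\simeq xV'(x),\qquad |V'(e^hx)-V'(x)|\lesssim|V'(x)|\,|h|^\theta\quad(|h|\le1)
\end{equation}
for some $\theta>0$. In \cite{DM2} they obtained $q=2$ under the same assumptions. To our knowledge these are the best results available for \eqref{eq:L}. For related progress in step three, see the theorem of Han and Yang on the Engel group \cite{HY}.

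Our first result requires nothing of $V$.

\begin{thm}\label{thm:A}
Let $\opL$ be as in \eqref{eq:L}. The following estimates hold with constants independent of $V$.
\begin{enumerate}
\item If $1<p<\infty$ and $s>n|1/p-1/2|$, then $\|\mm(\opL)\|_{L^p\to L^p}\lesssim_{p,s}\|\mm\|_{\infty,s}$.
\item If $n_1=1$ and $s>n/2$, then $\|\mm(\opL)\|_{L^1\to L^{1,\infty}}\lesssim_s\|\mm\|_{\infty,s}$.
\end{enumerate}
\end{thm}

In the plane, this is the Mihlin--H\"ormander theorem \cite[Theorem 1.1(ii)]{DM1} with all hypotheses on $V$ removed. The coefficient may vanish on open sets, have infinitely many wells, or grow arbitrarily fast. For example, $V(x)=e^{2x}$ gives the distinguished Laplacian on the $ax+b$ group. There the theorem of Hebisch and Steger \cite{HS} requires $s>3/2$, while the sharp weak type bound for the imaginary powers was recently found by Yang \cite{Y}.

To obtain $L^1$ bounds and $L^2$ Sobolev conditions we make an assumption on the averages of $V$, of the type used by Shen \cite{Sh} for Schr\"odinger operators.

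\begin{dfn}
Set $\Phi(x,r)=r^{2-n_1}\int_{B(x,r)}V$. For $\kappa\ge1$, we write $V\in\doub(\kappa)$ if $\Phi>0$ and
\begin{equation}\label{eq:D}
\kappa^{-1}\lambda^{1/\kappa}\le\frac{\Phi(x,\lambda r)}{\Phi(x,r)}\le\kappa\lambda^\kappa\qquad(x\in\RR^{n_1},\ r>0,\ \lambda\ge1).
\end{equation}
\end{dfn}

If $n_1\le2$, then \eqref{eq:D} holds for some $\kappa$ exactly when $V(x)\,dx$ is a doubling measure, because doubling implies reverse doubling. In every dimension it holds if $V\simeq v(|x|)$ with $v$ nondecreasing, doubling and nonzero, since then $\Phi(x,r)\simeq r^2v(|x|+r)$. This covers \eqref{eq:DM} and the class from \cite{RS} described above. It also holds for finite sums of positive powers of moduli of nonzero polynomials.

\begin{thm}\label{thm:B}
Let $n_1,n_2$ be arbitrary, $V\in\doub(\kappa)$ and $s>n/2$.
\begin{enumerate}
\item If $\supp\mm\subseteq[-1,1]$, then $\sup_{t>0}\|\mm(t\opL)\|_{L^1\to L^1}\lesssim_{V,s}\|\mm\|_{L^2_s}$.
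\item For all $\mm$ and all $p\in(1,\infty)$,
\[
\|\mm(\opL)\|_{L^1\to L^{1,\infty}}\lesssim_{V,s}\|\mm\|_{2,s},\qquad\|\mm(\opL)\|_{L^p\to L^p}\lesssim_{V,s,p}\|\mm\|_{2,s}.
\]
\end{enumerate}
In particular, the Bochner--Riesz means $(1-t\opL)_+^\gamma$ are bounded on $L^1$, uniformly in $t>0$, whenever $\gamma>(n-1)/2$.
\end{thm}

This answers the question of \cite{DM1} affirmatively in all dimensions, and contains the main theorems of \cite{DM1,DM2}.

The thresholds in both theorems are optimal for every $V$ that is not almost everywhere zero (Section \ref{ss:transplant}). One would like to merge the two theorems by dropping the assumption in Theorem \ref{thm:B}. Both of its parts then become false.

\begin{thm}\label{thm:C}
Let $n_1=n_2=1$ and $s\ge0$.
\begin{enumerate}
\item There is a smooth $V\ge0$ with the following property. If $1<p<\infty$, $1\le q\le\infty$, and $\|\mm(\opL)\|_{L^p\to L^p}\lesssim\|\mm\|_{L^q_s}$ for all $\mm\in C_c^\infty([1/2,2])$, then
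\[
s\ge2\,|1/p-1/2|+1/q.
\]
\item If $V(x)=e^{2x}$ and $\|\mm(\opL)\|_{L^1\to L^1}\lesssim\|\mm\|_{L^\infty_s}$ for all such $\mm$, then $s\ge3/2$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:A} and Sobolev's embedding, $s>2|1/p-1/2|+1/q$ is sufficient for every $V$. So in the plane the range of $(p,q,s)$ that works for all coefficients is determined up to endpoints. Part (ii) is an elementary fact about the $ax+b$ group, included for completeness and with no claim of novelty. We do not decide whether Theorem \ref{thm:A}(ii) holds for arbitrary $V$ when $n_1\ge2$.

\subsection{Proof strategy}
The Fourier transform in $y$ turns $\opL$ into the family of Schr\"odinger operators $\opH_\tau=-\Delta_x+\tau V$, with $\tau=|\xi|^2$. As in \cite{MM,DM1}, we estimate kernels against powers of $|y-y'|$, which amounts to differentiating in $\tau$. In \cite{DM1,DM2} this is done through the eigenvalues and eigenfunctions of $\opH_\tau$. We use instead that $e^{-(1-it)\opH_\tau}$ remains a contraction when $\tau$ is rotated by an angle of order $1/(1+|t|)$. By Cauchy's inequalities, each derivative $\tau\partial_\tau$ then costs one derivative of the multiplier, whatever $V$ is. This should be compared with Hebisch's treatment of metabelian groups \cite{He2}. Uniformity in $V$ for a single Schr\"odinger operator goes back to \cite{He1}; see also \cite{O}.

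The resulting estimate concerns one dyadic range of eigenvalues of $\opL$ and one dyadic range of $|\xi|$. For $1<p<\infty$ these pieces are summed by a two-parameter version of Stein's square function proof of the H\"ormander theorem \cite[Chapter IV]{St1}. For the weak type bound we use a Calder\'on--Zygmund decomposition into boxes adapted to $V$, modelled on that of \cite{HS}, followed by a second decomposition in $y$ alone. We also borrow the use of approximate identities from \cite{DMc}, and the choice of the height of the decomposition from \cite{SW}.

The passage from $q=\infty$ to $q=2$ requires a bound for the spectral measure of $\opH_\tau$, averaged in $\tau$. As in the spectral averaging method for random operators \cite{CH}, we reduce this to a resolvent bound at one nonreal value of $\tau$. There the potential is absorbing, and a Morawetz estimate (cf.\ \cite{PV}) applies with no regularity of $V$.

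\subsection{Structure of the paper}
Section \ref{s:weighted} contains the weighted estimate on which everything rests. The two parts of Theorem \ref{thm:A} are proved in Sections \ref{s:Lp} and \ref{s:weak}. Section \ref{s:averaging} is devoted to spectral averaging, and Section \ref{s:doubling} completes the proof of Theorem \ref{thm:B}. The lower bounds are in Section \ref{s:sharp}.

\subsection{Notation}
We write $z=(x,y)$, $z'=(x',y')$ and $V(S)=\int_SV$. The integral kernel of $T$ is $\Kern_T$, and estimates for $\Kern_T(\cdot,z')$ are meant for almost all $z'$. The kernel of $e^{t\Delta_x}$ is $g_t(x-x')$. The Hardy--Littlewood maximal operators in $x$ and in $y$ are $\Max_x$ and $\Max_y$. Implicit constants may always depend on $n_1,n_2$ and on fixed cutoffs.

Fix a nonnegative $\chi\in C_c^\infty((1/2,2))$ with $\sum_{k\in\ZZ}\chi(2^k\cdot)=1$ on $(0,\infty)$, and a real $\tilde\chi\in C_c^\infty((1/8,8))$ equal to $1$ on $[1/4,4]$. Let $\chi_0=\sum_{k\ge0}\chi(2^k\cdot)$ and $\chi_0(0)=1$, so that $\chi_0=1$ on $[0,1]$. Set
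\[
P_\rho=\chi(\rho|D_y|),\qquad\tilde P_\rho=\tilde\chi(\rho|D_y|),\qquad P_{\ge\rho}=\chi_0(\rho|D_y|).
\]
Finally, $(\varphi_\ell)_{\ell\ge0}$ is a standard Littlewood--Paley family of even Schwartz functions on $\RR$, with $\sum_\ell\hat\varphi_\ell=1$ and $\supp\hat\varphi_\ell\subseteq[-2^\ell,2^\ell]$.

\section{A universal weighted Plancherel estimate}\label{s:weighted}

\subsection{Summary of the results}
For $r,\rho>0$ and $a\ge0$, let
\begin{gather*}
\varpi_{r,\rho}(z,z')=1+|x-x'|/r+|y-y'|/\rho,\\
\Nm_a^{r,\rho}(T)=(r^{n_1}\rho^{n_2})^{1/2}\,\|\varpi_{r,\rho}(\cdot,z')^a\,\Kern_T(\cdot,z')\|_2 .
\end{gather*}
The latter is a function of $z'$. By the H\"older and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq:holder}
\Nm_a\le\Nm_0^{1-a/M}\Nm_M^{a/M}\quad(a\le M),\qquad\int\varpi^b|\Kern_T|\,dz\lesssim_{a,b}\Nm_a\quad(a>b+n/2).
\end{equation}
For $F:[0,\infty)\to\CC$ and $M\in\NN$, put $\|F\|_{(M)}=\max_{j\le M}\sup_\lambda(1+\lambda)^{M+n_1}|F^{(j)}(\lambda)|$.

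\begin{thm}\label{thm:weighted}
Let $0\le V\in L^1_\loc$ and $r,\rho>0$, and write $\Nm_a=\Nm_a^{r,\rho}(F(r^2\opL)P_\rho)$. The following hold uniformly in $V,r,\rho,z'$.
\begin{enumerate}
\item $\Nm_0\lesssim\|F\|_{(0)}$, and $\Nm_M\lesssim_M\|F\|_{(M+1)}$ for all $M\in\NN$.
\item If $F$ is continuous, $\supp F\subseteq[1/4,4]$ and $0\le a<s$, then $\Nm_a\lesssim_{a,s}\|F\|_{L^\infty_s}$.
\item Suppose that $\Nm_0\le C\|F\|_2$ for all smooth $F$ supported in $[1/8,8]$. Then \textup{(ii)} holds with $L^2_s$ in place of $L^\infty_s$, and with a constant depending also on $C$.
\end{enumerate}
\end{thm}

We also need a stability property.

\begin{lem}\label{lem:limit}
Let $0\le V_k\to V$ in $L^1_\loc$, and let $\mm$ be bounded. Then $\mm(\opL_{V_k})\to\mm(\opL_V)$ strongly on $L^2$. Hence each $L^p\to L^p$ or $L^1\to L^{1,\infty}$ norm of $\mm(\opL_V)$ is at most the lower limit of the corresponding norms of $\mm(\opL_{V_k})$.
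\end{lem}

\subsection{Reduction to Schr\"odinger operators}
For $\Re\tau>0$, let $\opH_\tau$ be the m-sectorial operator associated with the form
\[
\mathfrak h_\tau(u,v)=\int\nabla u\cdot\nabla\bar v+\tau\int Vu\bar v\quad\text{on}\quad\mathscr F=W^{1,2}(\RR^{n_1})\cap L^2(V\,dx),
\]
and let $\opH_0=-\Delta_x$. The $\opH_\tau$ form a holomorphic family of type (B), with numerical range in the sector between the rays through $1$ and $\tau$. Therefore \cite[Chapters VII and IX]{K}
\begin{equation}\label{eq:sector}
e^{-\zeta\opH_\tau}\text{ is a contraction, holomorphic in $\tau$, for }|\arg\zeta|+|\arg\tau|<\pi/2.
\end{equation}

The space $C_c^\infty$ is dense in $\mathscr F$ \cite[Theorem 1.8.1]{Da}. So finite sums of products $u(x)v(y)$ of test functions are a core for the direct integral of the forms $\mathfrak h_{|\xi|^2}$, and the Fourier transform in $y$ identifies $\opL$ with $\int^\oplus\opH_{|\xi|^2}\,d\xi$. In particular,
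\begin{equation}\label{eq:kernel}
\Kern_{F(\opL)P_\rho}(z,z')=(2\pi)^{-n_2}\int\chi(\rho|\xi|)\,\Kern_{F(\opH_{|\xi|^2})}(x,x')\,e^{i\xi\cdot(y-y')}\,d\xi.
\end{equation}
The map $f\mapsto f(r\cdot,\rho\cdot)$ conjugates
\begin{equation}\label{eq:scaling}
(r^2\opL_V,\ \rho|D_y|)\quad\text{to}\quad(\opL_W,\ |D_y|),\qquad W(x)=r^2\rho^{-2}V(rx).
\end{equation}
Since $\Phi_W(x,t)=\rho^{-2}\Phi_V(rx,rt)$, this preserves each class $\doub(\kappa)$.

Let $X_t$ be Brownian motion with generator $\Delta_x$, and let $A_t=\int_0^tV(X_{t'})\,dt'$, which is almost surely finite for almost every starting point. Let $\nu_{x,x'}$ be the conditional Wiener measure on paths from $x$ to $x'$ in time $1$; its mass is $g_1(x-x')$. By the Feynman--Kac formula \cite[Section 6]{Si} and analytic continuation, $e^{-\opH_\tau}$ has kernel
\begin{equation}\label{eq:FK}
k_\tau(x,x')=\int e^{-\tau A_1}\,d\nu_{x,x'},\qquad|k_\tau(x,x')|\le g_1(x-x')\qquad(\Re\tau>0).
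\end{equation}
Likewise $e^{-t\opL}f(x,y)=\EE_x[(e^{A_t\Delta_y}f)(X_t,y)]$, so $e^{-t\opL}$ is a symmetric diffusion semigroup in the sense of \cite{St2}.

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Let $A^k_t$ correspond to $V_k$. For every ball $B$,
\[
\int\EE_x\bigl[|A_t^k-A_t|\,;\,X_{[0,t]}\subseteq B\bigr]\,dx\le t\,\|V_k-V\|_{L^1(B)}\to0.
\]
By the Feynman--Kac formula and dominated convergence, the Schr\"odinger semigroups converge strongly for every $\tau>0$, and thus $\opL_{V_k}\to\opL_V$ in the strong resolvent sense. This gives the claim, because $\mm$ is continuous off $0$ and $\opL_V$ is injective. The norm bounds follow from Fatou's lemma.
\end{proof}

\subsection{Proof of the weighted estimate}
By \eqref{eq:scaling} we may take $r=\rho=1$. Suppose first that $\supp F\subseteq[0,2]$. By \eqref{eq:FK}, $\|F(\opH_\tau)\|_{L^1\to L^2}\lesssim\|F\|_\infty$, so $\Nm_0\lesssim\|F\|_\infty$ by \eqref{eq:kernel} and Plancherel's theorem.

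Next, extend $F$ to a function supported in $[-1,2]$ with comparable $C^{M+1}$ norm, and let $G(\lambda)=e^{2\lambda}F(\lambda)$. Then, for $\tau>0$,
\begin{equation}\label{eq:subord}
\Kern_{F(\opH_\tau)}(\cdot,x')=\frac1{2\pi}\int\hat G(t)\,e^{-\zeta\opH_\tau}k_\tau(\cdot,x')\,dt,\qquad\zeta=1-it.
\end{equation}
Let $\tau\in[1/4,4]$. By \eqref{eq:sector} and \eqref{eq:FK}, the $L^2$-valued function $e^{-\zeta\opH_\tau}k_\tau(\cdot,x')$ is holomorphic and uniformly bounded on a disc about $\tau$ of radius $c/|\zeta|$, with $c$ absolute. Hence
\begin{equation}\label{eq:cauchy}
\|\partial_\tau^j\,e^{-\zeta\opH_\tau}k_\tau(\cdot,x')\|_2\lesssim_j|\zeta|^j.
\end{equation}

For the weight in $x$ we use Davies's method \cite{Da}. Let $\phi$ be real and bounded with $|\nabla\phi|\le1/|\zeta|$, and let $u_\sigma=e^{-\sigma\zeta\opH_\tau}u$. Since $\Re\zeta=1$,
\begin{align*}
\partial_\sigma\|e^\phi u_\sigma\|_2^2&=-2\Re\bigl(\zeta\,\mathfrak h_\tau(u_\sigma,e^{2\phi}u_\sigma)\bigr)\\
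&\le-2\|e^\phi\nabla u_\sigma\|_2^2+4\|e^\phi\nabla u_\sigma\|_2\|e^\phi u_\sigma\|_2\le2\|e^\phi u_\sigma\|_2^2.
\end{align*}
Letting $\phi$ increase to $|\cdot-x'|/|\zeta|$ and using \eqref{eq:FK}, we get
\begin{equation}\label{eq:davies}
\bigl\||\cdot-x'|^Me^{-\zeta\opH_\tau}k_\tau(\cdot,x')\bigr\|_2\lesssim_M|\zeta|^M.
\end{equation}
Now \eqref{eq:kernel}, \eqref{eq:subord}, \eqref{eq:cauchy}, \eqref{eq:davies} and Plancherel's theorem give
\[
\Nm_M\lesssim_M\int|\hat G(t)|(1+|t|)^M\,dt\lesssim_M\|F\|_{C^{M+1}}.
\]

For general $F$, write $F=F\chi_0+\sum_{i\ge1}G_i(2^{-i}\cdot)$ with $G_i=F(2^i\cdot)\chi$. Then $\|G_i\|_{C^M}\lesssim_M2^{-in_1}\|F\|_{(M)}$, while $\Nm_a^{1,1}\le2^{in_1/4}\Nm_a^{r,1}$ for $r=2^{-i/2}$. Summing over $i$ proves (i).

For (ii) and (iii) we argue as in \cite{MaMe}. Let $q=\infty$ or $q=2$ respectively, let $\|F\|_{L^q_s}=1$, and write $F=\sum_\ell F_\ell$ with $F_\ell=\tilde\chi\cdot(F*\varphi_\ell)$. Then $\|F_\ell\|_q\lesssim2^{-\ell s}$ and $\|F_\ell\|_{(M+1)}\lesssim_M2^{\ell(M+2-s)}$. By (i) and \eqref{eq:holder}, the contribution of $F_\ell$ to $\Nm_a$ is $O(2^{\ell(a+2a/M-s)})$. This is summable when $M$ is large. \qed

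\section{$L^p$ bounds for arbitrary coefficients}\label{s:Lp}

Here we prove Theorem \ref{thm:A}(i). Let $\psi(\lambda)=e^{-\lambda}-e^{-2\lambda}$ and $S_{jk}=\psi(2^j\opL)\tilde P_{2^k}$. For any choice of signs,
\[
\sum_j\pm\psi(2^j\lambda)=\lambda\int_0^\infty e^{-t\lambda}\sum_j\pm\chr_{[2^j,2^{j+1})}(t)\,dt.
\]
Stein's theorem \cite[Chapter IV]{St2} states that, for the generator of a symmetric diffusion semigroup and $1<p<\infty$, the multiplier $\lambda\int_0^\infty e^{-t\lambda}b(t)\,dt$ has $L^p$ norm at most $C_p\|b\|_\infty$. The operators $\sum_k\pm\tilde P_{2^k}$ are uniformly bounded on $L^p$ too. Khinchin's inequality for two independent sequences of signs therefore gives
\begin{equation}\label{eq:square}
\Bigl\|\Bigl(\sum_{j,k}|S_{jk}f|^2\Bigr)^{1/2}\Bigr\|_p\lesssim_p\|f\|_p\qquad(1<p<\infty).
\end{equation}

Assume first that $s>n/2$ and $\|\mm\|_{\infty,s}=1$. Let $F_j=\mm(2^{-j}\cdot)\chi/\psi^2$ and $T_{jk}=F_j(2^j\opL)P_{2^k}$. Then $\mm(\opL)=\sum_{j,k}S_{jk}T_{jk}S_{jk}$ strongly on $L^2$. Choose $a\in(n/2,s)$. By Theorem \ref{thm:weighted}(ii), applied to $T_{jk}^*$, and the Cauchy--Schwarz inequality,
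\[
|T_{jk}f(z)|^2\lesssim r^{-n_1}\rho^{-n_2}\int\varpi_{r,\rho}(z,z')^{-2a}|f(z')|^2\,dz',\qquad r=2^{j/2},\ \rho=2^k.
\]
Now $(1+|x|+|y|)^{-2a}\le(1+|x|)^{-2an_1/n}(1+|y|)^{-2an_2/n}$, and both factors are integrable. So, for all $h\ge0$,
\[
\int|T_{jk}f|^2\,h\lesssim\int|f|^2\,\Max_y\Max_xh.
\]
If $2\le p<\infty$, then $\Max_y\Max_x$ is bounded on $L^{(p/2)'}$, whence
\[
\Bigl\|\Bigl(\sum_{j,k}|T_{jk}f_{jk}|^2\Bigr)^{1/2}\Bigr\|_p\lesssim_p\Bigl\|\Bigl(\sum_{j,k}|f_{jk}|^2\Bigr)^{1/2}\Bigr\|_p.
\]
With \eqref{eq:square} for $p$ and $p'$, this yields $|\langle\mm(\opL)f,g\rangle|\lesssim_p\|f\|_p\|g\|_{p'}$. The case $p<2$ follows by duality.

Now let $s>n|1/p-1/2|$ and $\|\mm\|_{\infty,s}=1$. Write $\mm=\sum_\ell\mm_\ell$, where $\mm_\ell\circ\exp=(\mm\circ\exp)*\varphi_\ell$. Then $\|\mm_\ell\|_\infty\lesssim2^{-\ell s}$. By the case just proved, $\|\mm_\ell(\opL)\|_{L^{p_1}\to L^{p_1}}\lesssim2^{\ell(\sigma-s)}$ for all $\sigma>n/2$ and $p_1\in(1,\infty)$. Interpolating with the $L^2$ bound gives $\|\mm_\ell(\opL)\|_{L^p\to L^p}\lesssim2^{\ell(\theta\sigma-s)}$, where $\theta=|1/p-1/2|/|1/p_1-1/2|$. This is summable if $\sigma$ is close to $n/2$ and $p_1$ is close to $1$ or $\infty$. \qed

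\section{The weak type bound for $n_1=1$}\label{s:weak}

\subsection{Summary of the results}
In this section $n_1=1$. By Lemma \ref{lem:limit}, in proving Theorem \ref{thm:A}(ii) we may assume that $V$ is bounded above and below by positive constants. These constants will not enter any estimate.

Let $R\ge1$, and let $(F_j)_{j\in\ZZ}$ be functions on $[0,\infty)$ such that, uniformly in $j$ and $R$,
\begin{equation}\label{eq:adm}
\begin{gathered}
|F_j(\lambda)|\lesssim\min\{\lambda,\lambda^{-1}\},\qquad\|F_j\|_{(M)}\lesssim_MR^M\quad(M\in\NN),\\
\lambda\mapsto F_j(\lambda^2)\text{ has Fourier transform supported in }[-R,R].
\end{gathered}
\end{equation}
Set $T_j=F_j(4^j\opL)$. We write $A\lessapprox B$ if $A\lesssim_\epsilon R^\epsilon B$ for every $\epsilon>0$.

\begin{prp}\label{prp:weak}
The operator $T=\sum_jT_j$ satisfies $\|T\|_{L^1\to L^{1,\infty}}\lessapprox R^{n/2}$.
\end{prp}

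This implies Theorem \ref{thm:A}(ii). Indeed, let $\|\mm\|_{\infty,s}=1$, and put
\[
G_j(\lambda)=\lambda^{-2}\mm(4^{-j}\lambda^2)\chi(|\lambda|),\qquad F_{j,\ell}(\lambda^2)=2^{\ell s}\lambda^2(G_j*\varphi_\ell)(\lambda).
\]
The $M$th derivative of $G_j*\varphi_\ell$ is $O(2^{\ell(M-s)})$ everywhere. For $|\lambda|\notin[1/4,4]$ it is $O(2^{-\ell N}(1+|\lambda|)^{-N})$ for all $N$. Thus $(F_{j,\ell})_j$ satisfies \eqref{eq:adm} with $R=2^\ell$. Moreover $\mm(\opL)=\sum_\ell2^{-\ell s}\sum_jF_{j,\ell}(4^j\opL)$. If $s>n/2$, the weak type norms of the terms decay geometrically in $\ell$, and so they can be summed.

The rest of the section proves Proposition \ref{prp:weak}. We may assume that only finitely many $F_j$ are nonzero.

\subsection{Boxes adapted to $V$}
For an interval or cube $I$, let $I^*$ be its concentric dilate by the factor $4R$. For a dyadic interval $I$, let $\hat I$ be its parent, and let $h_I$ be the least power of $2$ with
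\[
h_I^2\ge|I^*|\,V(I^*).
\]
Then $h_I\le h_{\hat I}$. A \emph{box} is a set $S=I\times J$, where $I$ is a dyadic interval and $J\subseteq\RR^{n_2}$ is a dyadic cube with side in $[h_I,h_{\hat I}]$. We put $S^*=I^*\times J^*$.

The boxes containing a given point form a chain: one doubles $J$ until its side is $h_{\hat I}$, and then one doubles $I$. Consecutive boxes have ratio of measures at most $2^{n_2}$, and the chain shrinks to the point at one end and has unbounded measure at the other. So the usual stopping time argument applies. For $f\in L^1$ and $\beta>0$, it produces disjoint boxes $S$, with union $\Omega$, such that
\begin{equation}\label{eq:CZ}
\beta|S|<\int_S|f|\le2^{n_2}\beta|S|,\qquad|f|\le\beta\text{ a.e.\ off }\Omega.
\end{equation}

By \eqref{eq:adm} and finite propagation speed for $\opH_\tau$, the operator $T_j$ enlarges supports in $x$ by at most $R2^j$. We shall also use the following consequence of \eqref{eq:holder}. Suppose that, at $z'$,
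\begin{equation}\label{eq:hyp}
\Nm_0^{r,\rho}(U)\lesssim\theta\le1,\qquad\Nm_M^{r,\rho}(U)\lesssim_MR^{M+1}\quad(M\in\NN).
\end{equation}
Taking $a$ close to $b+n/2$ and $M$ large gives $\int\varpi_{r,\rho}^b|\Kern_U|\,dz\lessapprox\theta^{1/2}R^{n/2+b}$ for $b=0,1$. That is, for all $\rho'>0$,
\begin{equation}\label{eq:tail}
\int|\Kern_U|\,dz\lessapprox\theta^{1/2}R^{n/2},\qquad\int_{|y-y'|\ge R\rho'}|\Kern_U|\,dz\lessapprox\theta^{1/2}R^{n/2}\frac\rho{\rho'}.
\end{equation}
By Theorem \ref{thm:weighted}(i), \eqref{eq:hyp} holds for $U=T_jP_\rho$ with $r=2^j$ and $\theta=1$. The same is true with $T_j$ replaced by $T_j^0=F_j(-4^j\partial_x^2)$, which is the case $V=0$.

\subsection{Small scales}

\begin{lem}\label{lem:small}
If $f\in L^2$ is supported in a box $S=I\times J$ with $|I|=2^i$, then
\[
\sum_{j\le i}\|T_jf\|_{L^1(\RR^n\setminus S^*)}\lessapprox R^{n/2}\|f\|_1.
\]
\end{lem}

\begin{proof}
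Let $\rho$ be the side of $J$, and $\rho_j=2^{(j-i)/4}\rho$. As $T_jf$ vanishes for $x\notin I^*$, only the region $|y-y'|\ge R\rho$ of the kernel matters. Split
\[
T_j=\sum_{k<0}T_jP_{2^k\rho_j}+T_j^0P_{\ge\rho_j}+\sum_{k\ge0}(T_j-T_j^0)P_{2^k\rho_j}.
\]
By \eqref{eq:tail}, the first sum contributes $\lessapprox R^{n/2}(\rho_j/\rho)\|f\|_1$. So does the middle term, whose kernel is the product of a function of $x-x'$ with $L^1$ norm $O(R^{1/2})$ and a Schwartz function of $y-y'$ at scale $\rho_j$. These bounds are summable over $j\le i$.

For the last sum, let $u\in L^2(\RR)$ be supported in $I$, and let $0\le t\le R2^j$. Duhamel's formula reads
\[
\bigl(\cos t\sqrt{\opH_\tau}-\cos t\sqrt{\opH_0}\bigr)u=-\int_0^t\frac{\sin(t-t')\sqrt{\opH_\tau}}{\sqrt{\opH_\tau}}\,\tau V\cos\bigl(t'\sqrt{\opH_0}\bigr)u\,dt'.
\]
By d'Alembert's formula, $\int_0^t\|V\cos(t'\sqrt{\opH_0})u\|_1\,dt'\le V(I^*)\|u\|_1$. The $L^1\to L^2$ norm of the quotient is $\lesssim R2^j\|(1+4^j\opH_\tau)^{-1/2}\|_{L^1\to L^2}\lesssim R2^{j/2}$, by the one-dimensional Sobolev inequality. The Fourier transform in \eqref{eq:adm} has $L^1$ norm $O(R)$, so
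\[
2^{j/2}\|(F_j(4^j\opH_\tau)-F_j(4^j\opH_0))u\|_2\lesssim R^2\,2^j\tau V(I^*)\|u\|_1\le R^2\,2^{j-i}\tau\rho^2\|u\|_1.
\]
Hence, for $x'\in I$, the $k$th term of the last sum satisfies \eqref{eq:hyp} at the scales $(2^j,2^k\rho_j)$ with $\theta=\min\{1,R^22^{(j-i)/2-2k}\}$. Since $\theta^{1/2}\le(R^22^{(j-i)/2-2k})^\epsilon$ for $0<\epsilon\le1/2$, the first bound in \eqref{eq:tail} can be summed over $k\ge0$ and $j\le i$.
\end{proof}

\subsection{Large scales}
Let $E_Iu=\chr_I|I|^{-1}\int_Iu$, acting in $x$. For $l\ge1$ define
\begin{gather*}
\opA_I=E_IP_{\ge h_{\hat I}},\qquad\Pi_{j,l}=\sum_{|I|=2^{j-l}}(\chr_I-\opA_I),\\
U_{j,l}=T_j\Pi_{j,l},\qquad\theta_l=\min\{1,R2^{-l/2}\}.
\end{gather*}
Below, $Q$ runs over dyadic intervals, and all sums over $j$ are finite.

\begin{lem}\label{lem:L2}
For all $v_j\in L^2$,
\[
\Bigl\|\sum_jU_{j,l}v_j\Bigr\|_2^2\lesssim\theta_l^2\sum_j\sum_{|Q|=2^j}2^{-j}\int\|v_j(\cdot,y)\|_{L^1(Q)}^2\,dy.
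\]
\end{lem}

\begin{proof}
By \eqref{eq:adm}, $\sum_j\|(1+4^j\opL)^{1/2}T_j^*g\|_2^2\lesssim\|g\|_2^2$. So, by duality, it is enough to prove
\begin{equation}\label{eq:dual}
2^j\sum_{|Q|=2^j}\int\sup_{x\in Q}|\Pi_{j,l}w(x,y)|^2\,dy\lesssim\theta_l^2\bigl(\|w\|_2^2+4^j\|\opL^{1/2}w\|_2^2\bigr).
\end{equation}
We have $\sup_Q|\Pi_{j,l}w|\lesssim\Max_y(\sup_Q|w|)$ and $2^j\sup_Q|w|^2\lesssim\int_Q(|w|^2+4^j|\partial_xw|^2)\,dx$. This gives \eqref{eq:dual} without the factor $\theta_l^2$.

To gain the factor $R^22^{-l}$, bound the supremum over $Q$ by the sum of the suprema over the intervals $I\subseteq Q$ of length $2^{j-l}$, and write
\[
\chr_I-\opA_I=(\chr_I-E_I)+E_I(1-P_{\ge h_{\hat I}}).
\]
For the first term, use $\sup_I|w-E_Iw|^2\le|I|\int_I|\partial_xw|^2\,dx$. The second term is constant on $I$ and involves only frequencies $|\xi|>1/h_{\hat I}$. For these, $1/V(\hat I^*)\le4|\xi|^2|\hat I^*|$, so every $u\in W^{1,2}(\RR)$ satisfies
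\[
\sup_{\hat I^*}|u|^2\le2|\hat I^*|\int_{\hat I^*}|u'|^2+\frac2{V(\hat I^*)}\int_{\hat I^*}V|u|^2\lesssim R2^{j-l}\int_{\hat I^*}\bigl(|u'|^2+|\xi|^2V|u|^2\bigr).
\]
Apply Plancherel's theorem in $y$ for each $I$, and sum. As the $\hat I^*$ have overlap $O(R)$, we obtain \eqref{eq:dual}.
\end{proof}

\begin{lem}\label{lem:large}
For all $v_j\in L^1\cap L^2$,
\[
\Bigl\|\sum_jU_{j,l}v_j\Bigr\|_{L^{1,\infty}}\lessapprox\theta_l^{1/2}R^{n/2}\sum_j\|v_j\|_1.
\]
\end{lem}

\begin{proof}
We first check that $U_{j,l}P_\rho=T_jP_\rho\Pi_{j,l}$ satisfies \eqref{eq:hyp} with $r=2^j$ and $\theta=\theta_l$. The bound for $\Nm_0$ follows from Lemma \ref{lem:L2}, since $\|P_\rho f\|_{L^2_yL^1_x}\lesssim\rho^{-n_2/2}\|f\|_1$. As for $\Nm_M$, note that $P_\rho\opA_I=0$ if $h_{\hat I}\ge4\rho$. Otherwise $\int\varpi_{r,\rho}^M|\Kern_{\opA_I}|\,dz\lesssim_M1$, and the bound follows from the one for $T_jP_\rho$ by Minkowski's inequality.

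Let $b\in L^2$ be supported in $Q\times J$, where $|Q|=2^j$ and $J$ is a cube of side $\rho$, and suppose that $\int b(x,y)\,dy=0$ for almost all $x$. Then $U_{j,l}b=\sum_kU_{j,l}P_{2^k\rho}b$ vanishes for $x\notin Q^*$. For $k\le0$ we use the second bound in \eqref{eq:tail}. For $k>0$ we use the first, together with $P_{2^k\rho}=P_{2^k\rho}\tilde P_{2^k\rho}$ and $\|\tilde P_{2^k\rho}b\|_1\lesssim2^{-k}\|b\|_1$. This gives
\begin{equation}\label{eq:hormander}
\|U_{j,l}b\|_{L^1(\RR^n\setminus(Q^*\times J^*))}\lessapprox\theta_l^{1/2}R^{n/2}\|b\|_1.
\end{equation}

Now let $\sum_j\|v_j\|_1=1$, $\alpha>0$ and $\beta=R^{n/2}\alpha/\theta_l$. For each $j$ and each $Q$ of length $2^j$, take the Calder\'on--Zygmund decomposition on $\RR^{n_2}$, at height $2^j\beta$, of the $L^1(Q)$-valued function $y\mapsto v_j(\cdot,y)|_Q$. The selected cubes $J$ satisfy $\sum_{j,Q,J}|Q^*\times J^*|\lesssim R^n/\beta$. By Lemma \ref{lem:L2}, the image of the good parts has squared $L^2$ norm $O(\theta_l^2\beta)$, and \eqref{eq:hormander} applies to each bad part. So the set where $|\sum_jU_{j,l}v_j|>\alpha$ has measure
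\[
\lessapprox\theta_l^2\beta\alpha^{-2}+R^n\beta^{-1}+\theta_l^{1/2}R^{n/2}\alpha^{-1}\lesssim\theta_l^{1/2}R^{n/2}\alpha^{-1}.\qedhere
\]
\end{proof}

\subsection{Conclusion}
Let $f\in L^1\cap L^2$ with $\|f\|_1=1$, let $\alpha>0$, and apply \eqref{eq:CZ} with $\beta=R^{n/2}\alpha$. For a selected box $S=I\times J$, write $f_S=f\chr_S$ and $|I|=2^{i(S)}$. By $L^2$ convergence we may assume that there are finitely many such boxes. With $v_{j,l}=\sum_{i(S)=j-l}f_S$, we have
\[
Tf=T(f\chr_{\RR^n\setminus\Omega})+\sum_S\sum_{j>i(S)}T_j\opA_If_S+\sum_S\sum_{j\le i(S)}T_jf_S+\sum_{l\ge1}\sum_jU_{j,l}v_{j,l}.
\]
We show that each of the four terms exceeds $\alpha$ in modulus on a set of measure $\lessapprox R^{n/2}/\alpha$.

The first term has squared $L^2$ norm $O(\beta)$, which suffices. The same is true of the second. To see this, let $g\in L^2$ and $G=\sup_i|\sum_{j>i}T_j^*g|$. By \eqref{eq:adm},
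\[
\Bigl|\sum_{j>i}F_j(4^j\lambda)-e^{-4^i\lambda}\sum_jF_j(4^j\lambda)\Bigr|\lesssim\min\{4^i\lambda,(4^i\lambda)^{-1}\}.
\]
The right-hand side is square-summable in $i$, and $\sup_t|e^{-t\opL}\cdot|$ is bounded on $L^2$ with an absolute constant \cite[Chapter III]{St2}. Hence $\|G\|_2\lesssim\|g\|_2$. Since $J$ has side at most $h_{\hat I}$, the pairing of the second term with $g$ is
\[
\lesssim\sum_S\|f_S\|_1\inf_S\Max_y\Max_xG\lesssim\beta\int_\Omega\Max_y\Max_xG\lesssim\beta|\Omega|^{1/2}\|g\|_2\le\beta^{1/2}\|g\|_2.
\]

For the third term, use Lemma \ref{lem:small} and $\sum_S|S^*|\lesssim R^n/\beta$. For the fourth, note that $\sum_j\|v_{j,l}\|_1\le1$ and $\sum_l\theta_l^{1/4}\lesssim\log(2R)$. It is then enough to apply Lemma \ref{lem:large} at the level $c\alpha\theta_l^{1/4}/\log(2R)$, with $c$ small, and to sum over $l$. This proves Proposition \ref{prp:weak}. \qed

\section{Spectral averaging}\label{s:averaging}

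\subsection{Summary of the results}
In this section and the next, $n_1$ is arbitrary, $V\in\doub(\kappa)$, and constants may depend on $\kappa$. From \eqref{eq:D} it follows that $V\,dx$ is doubling and that
\begin{equation}\label{eq:slow}
\Phi(x,r)\lesssim(1+|x-x'|/r)^D\,\Phi(x',r),\qquad D=n_1+\kappa.
\end{equation}

\begin{thm}\label{thm:averaging}
For all $x'$ and all continuous $F$ supported in $[1/8,8]$,
\[
\int_{1/4}^4\|\Kern_{F(\opH_\tau)}(\cdot,x')\|_2^2\,d\tau\lesssim\|F\|_2^2.
\]
\end{thm}

By \eqref{eq:kernel} and \eqref{eq:scaling}, this verifies the hypothesis of Theorem \ref{thm:weighted}(iii) for all $r,\rho$. That hypothesis also holds for $V=0$, by Plancherel's theorem. We deduce Theorem \ref{thm:averaging} from a resolvent bound.

\begin{prp}\label{prp:resolvent}
Let $E\in[1/8,8]$, $\epsilon\in(0,1]$ and $|\phi|\le g_1$. Then the function $u=(\opH_{2-i}-E-i\epsilon)^{-1}\phi$ satisfies $\int e^{-|x|}|u|\lesssim1$.
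\end{prp}

\begin{proof}[Proof of Theorem \ref{thm:averaging}]
By translation we may take $x'=0$. Let $\phi,E,\epsilon$ be as in Proposition \ref{prp:resolvent}. If $\Re\tau>0$ and $\Im\tau\le0$, the numerical range of $\opH_\tau$ lies in the closed lower half-plane. So $u_\tau=(\opH_\tau-E-i\epsilon)^{-1}\phi$ is defined and holomorphic near every such $\tau$, and
\begin{equation}\label{eq:imag}
U(\tau):=\Im\langle u_\tau,\phi\rangle=|\Im\tau|\int V|u_\tau|^2+\epsilon\|u_\tau\|_2^2\ge0.
\end{equation}
The function $U$ is harmonic on the lower half-disc with diameter $[1/8,5]$. The harmonic measure of this domain with pole at $2-i$ has density bounded below on $[1/4,4]$. Hence
\[
\int_{1/4}^4U(\tau)\,d\tau\lesssim U(2-i)\lesssim1.
\]
Up to a factor $\pi$, the left-hand side is the Poisson integral at $E+i\epsilon$ of the spectral measure of $\phi$, integrated over $\tau$. Multiplying by $|F(E)|^2$, integrating in $E$ and letting $\epsilon\to0$, we get
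\begin{equation}\label{eq:avg}
\int_{1/4}^4\|F(\opH_\tau)\phi\|_2^2\,d\tau\lesssim\|F\|_2^2.
\end{equation}
Finally, write $k_\tau=k_\tau(\cdot,0)$. Then
\[
\|\Kern_{F(\opH_\tau)}(\cdot,0)\|_2\le e^8\|F(\opH_\tau)k_\tau\|_2\lesssim\|F(\opH_\tau)k_{1/4}\|_2+\int_{1/4}^4\|F(\opH_\tau)\partial_\sigma k_\sigma\|_2\,d\sigma.
\]
By \eqref{eq:FK}, $|k_{1/4}|\le g_1$ and $|\partial_\sigma k_\sigma|\le4g_1$. So \eqref{eq:avg} and Minkowski's inequality complete the proof.
\end{proof}

\subsection{Two auxiliary inequalities}
The first is an inequality of Fefferman--Phong type (cf.\ \cite{Sh}), and the second is a Morawetz estimate. We include the proofs.

\begin{lem}\label{lem:FP}
For every cube $Q\subseteq\RR^{n_1}$ of side $\delta$ and every $u\in\mathscr F$,
\[
\int_Q|u|^2\lesssim\delta^2\int_Q|\nabla u|^2+\frac{|Q|}{V(Q)}\int_QV|u|^2.
\]
\end{lem}

\begin{proof}
Let $u_Q$ be the mean of $u$ on $Q$, and let $r$ run over the numbers $2^{-j}\sqrt{n_1}\,\delta$, $j\ge0$. For $x\in Q$ we have $|u(x)-u_Q|\lesssim\sum_rr^{1-n_1}\int_{Q\cap B(x,r)}|\nabla u|$. By \eqref{eq:D}, $V(B(x,r))\lesssim(r/\delta)^{n_1-2+1/\kappa}V(Q)$ for such $x$, so
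\[
\int_QV(Q\cap B(x,r))^2\,dx\lesssim(r/\delta)^{n_1-2+1/\kappa}r^{n_1}V(Q)^2.
\]
By Fubini's theorem and the Cauchy--Schwarz inequality,
\[
\frac1{V(Q)}\int_QV|u-u_Q|\lesssim\delta^{1-n_1/2}\|\nabla u\|_{L^2(Q)}\sum_r(r/\delta)^{1/(2\kappa)}.
\]
This bounds $|Q||u_Q|^2$ by the right-hand side of the statement. Poincar\'e's inequality does the same for $\int_Q|u-u_Q|^2$.
\end{proof}

\begin{lem}\label{lem:morawetz}
Let $E\in[1/8,8]$, $\epsilon\in(0,1]$, $v\in W^{2,2}(\RR^{n_1})$ and $f=-\Delta v-(E+i\epsilon)v$. Then
\[
\int(1+|x|)^{-3}|v|^2\lesssim\Gamma:=\int|f|\,(|v|+|\nabla v|).
\]
\end{lem}

\begin{proof}
Pairing the equation with $v$ gives $\epsilon\|v\|_2^2\le\Gamma$ and $\epsilon\|\nabla v\|_2^2\le9\Gamma$. Let $a=(N^2+|x|^2)^{1/2}$ with $N\ge1$. With constants independent of $N$,
\[
\nabla^2a\ge N^2a^{-3}\,\mathrm{Id},\quad|\nabla a|+|\Delta a|\lesssim1,\quad|\Delta^2a|\lesssim a^{-3},\quad|\Delta(a^{-3})|\lesssim N^{-2}a^{-3}.
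\]
The operator $Z=2\nabla a\cdot\nabla+\Delta a$ is skew-symmetric, and
\[
\Re\langle-\Delta v,Zv\rangle=2\int\nabla^2a(\nabla v,\nabla\bar v)-\frac12\int(\Delta^2a)|v|^2.
\]
The left-hand side is at most $|\langle f,Zv\rangle|+\epsilon|\langle v,Zv\rangle|\lesssim\Gamma$. Hence
\[
N^2\int a^{-3}|\nabla v|^2\lesssim\int a^{-3}|v|^2+\Gamma.
\]
On the other hand, pairing the equation with $a^{-3}v$ and taking real parts gives
\[
E\int a^{-3}|v|^2\le\int a^{-3}|\nabla v|^2+CN^{-2}\int a^{-3}|v|^2+\Gamma.
\]
Combine the last two inequalities and fix $N$ large.
\end{proof}

\subsection{Proof of the resolvent bound}
Let $\Theta=\int e^{-|x|}|u|$. We shall prove that
\begin{equation}\label{eq:goal}
\int e^{-|x|}|u|^2\lesssim\Theta+1,
\end{equation}
which implies $\Theta^2\lesssim\Theta+1$ and so Proposition \ref{prp:resolvent}. By \eqref{eq:imag},
\begin{equation}\label{eq:absorb}
\int V|u|^2\lesssim\Theta.
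\end{equation}
If $\omega>0$ is bounded and $|\nabla\omega|\le\omega$, then pairing the equation for $u$ with $\omega u$, taking real parts and discarding the potential term gives
\begin{equation}\label{eq:cacc}
\int\omega|\nabla u|^2\lesssim\int\omega\,(|u|^2+|\phi|^2).
\end{equation}

Let $\tilde V=V*e^{-|\cdot|}$. Then $|\nabla\tilde V|\le\tilde V$ and, by doubling, $\tilde V\lesssim_\delta V(Q)/|Q|$ on every cube $Q$ of side $\delta\le1$. Take $\omega=\min\{\tilde V,\Lambda\}$ with $\Lambda\ge1$. Multiply the inequality of Lemma \ref{lem:FP} by $\sup_Q\omega$, which is comparable to $\inf_Q\omega$, and sum over a grid of such cubes. This yields
\[
\int\omega|u|^2\le C\delta^2\int\omega|\nabla u|^2+C_\delta\int V|u|^2.
\]
For $\delta$ small, \eqref{eq:cacc} and \eqref{eq:absorb} now give
\[
\int\omega|u|^2\lesssim\Theta+\int\omega|\phi|^2.
\]
If $\tilde V(0)\ge1$, we take $\Lambda=1$; then $e^{-|x|}\le\omega\le1$ and \eqref{eq:goal} follows. Otherwise $\tilde V\le e^{|x|}$, and letting $\Lambda\to\infty$ we obtain
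\begin{equation}\label{eq:tildeV}
\int\tilde V|u|^2\lesssim\Theta+1.
\end{equation}

In the latter case, let $\varphi\ge0$ be a mollifier supported in $B(0,\delta)$, for a new $\delta\le1$, and let $v=\varphi*u$. Then $v\in W^{2,2}$ and
\[
-\Delta v-(E+i\epsilon)v=\varphi*\phi-(2-i)\,\varphi*(Vu).
\]
We have the pointwise bounds
\[
|v|+|\nabla v|\lesssim_\delta\chr_{B(0,1)}*|u|,\qquad|\varphi*(Vu)|^2\lesssim_\delta\tilde V\cdot\varphi*(V|u|^2).
\]
Hence the quantity $\Gamma$ of Lemma \ref{lem:morawetz} satisfies
\[
\Gamma\lesssim_\delta\Theta+\Bigl(\int V|u|^2\Bigr)^{1/2}\Bigl(\int\tilde V|u|^2\Bigr)^{1/2}\lesssim\Theta+1,
\]
by \eqref{eq:absorb} and \eqref{eq:tildeV}. With $\omega=(3+|x|)^{-3}$, that lemma gives $\int\omega|v|^2\lesssim_\delta\Theta+1$. Moreover, by \eqref{eq:cacc},
\[
\int\omega|u-v|^2\lesssim\delta^2\int\omega|\nabla u|^2\lesssim\delta^2\Bigl(\int\omega|u|^2+1\Bigr).
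\]
Fixing $\delta$ small, we conclude that $\int\omega|u|^2\lesssim\Theta+1$, which implies \eqref{eq:goal}. \qed

\section{The multiplier theorem for doubling coefficients}\label{s:doubling}

\subsection{Summary of the results}
We use the case $q=2$ of the following general result.

\begin{thm}[{\cite[Theorem 2.1]{DM1}}]\label{thm:abstract}
Let $\opL$ be nonnegative and self-adjoint on $L^2$ of a doubling metric measure space $(X,\dist,\mu)$. Let $k>0$, $q\in[2,\infty]$ and $\varsigma\ge1/q$. Assume that
\[
|\Kern_{e^{-r^k\opL}}(z,z')|\lesssim_N\mu(B(z',r))^{-1}(1+\dist(z,z')/r)^{-N}
\]
for all $N,r>0$, and that $\sup_{t>0}\|F(t\opL)\|_{L^1\to L^1}\lesssim_s\|F\|_{L^q_s}$ for all $s>\varsigma$ and all continuous $F$ supported in $[1/4,1]$. Then, for $s>\varsigma$, the estimates \textup{(i)} and \textup{(ii)} of Theorem \ref{thm:B} hold with $L^q_s$ in place of $L^2_s$, for multipliers with $\mm(0)=0$ in the case of \textup{(ii)}.
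\end{thm}

Let $h(x,r)=\Phi(x,r)^{1/2}$ and
\[
\varrho(z,z')=\inf\{r>0:|x-x'|\le r,\ |y-y'|\le h(x',r)\}.
\]
By \eqref{eq:D} and \eqref{eq:slow}, $\varrho$ is equivalent to a quasi-distance, the $\varrho$-ball of centre $z'$ and radius $r$ has measure comparable to $r^{n_1}h(x',r)^{n_2}$, and $1+\varrho(z,z')/r\lesssim\varpi_{r,h(x',r)}(z,z')^{2\kappa}$. By \cite{MaSe}, $\varrho^\gamma$ is equivalent to a distance for some $\gamma>0$, and Lebesgue measure is doubling for it. So Theorem \ref{thm:B} follows from Theorem \ref{thm:abstract}, with $k=2/\gamma$ and $\varsigma=n/2$, and the next result.

\begin{prp}\label{prp:hyp}
Let $V\in\doub(\kappa)$ and $r>0$.
\begin{enumerate}
\item $|\Kern_{e^{-r^2\opL}}(z,z')|\lesssim_Nr^{-n_1}h(x',r)^{-n_2}\,\varpi_{r,h(x',r)}(z,z')^{-N}$ for all $N>0$.
\item $\|F(r^2\opL)\|_{L^1\to L^1}\lesssim_s\|F\|_{L^2_s}$ if $s>n/2$ and $\supp F\subseteq[1/4,1]$.
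\end{enumerate}
\end{prp}

By \eqref{eq:scaling}, it is enough to prove this for $r=1$.

\subsection{Heat kernel bounds}

\begin{lem}\label{lem:moments}
For every $a\in\RR$,
\[
\int A_1^a\,d\nu_{x,x'}\lesssim_a\Phi(x',1)^ae^{-|x-x'|^2/10}.
\]
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:moments}
\EE_xA_t^a\lesssim_a\Phi(x,\sqrt t)^a.
\end{equation}
By doubling, $g_t*V(x)\simeq\Phi(x,\sqrt t)/t$. Integrating in $t$ and using \eqref{eq:D}, we get $\EE_xA_t\simeq\Phi(x,\sqrt t)$. For integers $N\ge2$, the Markov property gives
\[
\EE_xA_t^N\le N\int_0^t\!\int g_{t'}(x-x')\,V(x')\,\EE_{x'}A_t^{N-1}\,dx'\,dt'.
\]
Since $g_{t'}(x)(1+|x|/\sqrt t)^{DN}\lesssim_Ng_{2t'}(x)$ for $t'\le t$, induction and \eqref{eq:slow} prove \eqref{eq:moments} for $a=N$, and thus for all $a\ge0$.

For $a<0$ we may take $t=1$ by scaling. By the Paley--Zygmund inequality, there is $c\in(0,1)$ such that $\PP_{x'}(A_{t'}\ge c\,\Phi(x',\sqrt{t'}))\ge c$ for all $x',t'$. For an integer $M\ge1$ and $|x'-x|\le M$, we have $c\,\Phi(x',M^{-1/2})\ge c'M^{-D-\kappa}\Phi(x,1)$. Dividing $[0,1]$ into $M$ equal parts and using the Markov property, we obtain
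\[
\PP_x\bigl(A_1<c'M^{-D-\kappa}\Phi(x,1)\bigr)\le(1-c)^M+\PP_x\Bigl(\sup_{t'\le1}|X_{t'}-x|>M\Bigr).
\]
The right-hand side decays exponentially in $M$, and \eqref{eq:moments} follows.

Finally, $A_1^{2a}\lesssim_aA_{1/2}^{2a}+(A_1-A_{1/2})^{2a}$ for every real $a$. As $g_{1/2}$ is bounded, the Markov property, time reversal and \eqref{eq:moments} give $\int A_1^{2a}\,d\nu_{x,x'}\lesssim_a\Phi(x,1)^{2a}+\Phi(x',1)^{2a}$. The lemma follows from the Cauchy--Schwarz inequality and \eqref{eq:slow}.
\end{proof}

By \eqref{eq:FK},
\[
\Kern_{e^{-\opL}}(z,z')=\int(4\pi A_1)^{-n_2/2}e^{-|y-y'|^2/(4A_1)}\,d\nu_{x,x'}.
\]
The exponential is $O(\min\{1,A_1^N|y-y'|^{-2N}\})$, so Lemma \ref{lem:moments} proves Proposition \ref{prp:hyp}(i).

\subsection{The $L^1$ estimate}
Let $s>n/2\ge1$, let $\|F\|_{L^2_s}=1$, and abbreviate $\Phi=\Phi(x',1)$. Lemma \ref{lem:moments} with $a=\pm1$ gives
\begin{equation}\label{eq:ends}
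\|k_\tau(\cdot,x')\|_2\lesssim(\tau\Phi)^{-1},\qquad\|k_\tau(\cdot,x')-g_1(\cdot-x')\|_2\lesssim\tau\Phi.
\end{equation}
By the first of these bounds and \eqref{eq:kernel},
\begin{equation}\label{eq:high}
\Nm_0^{1,\rho}(F(\opL)P_\rho)\lesssim\rho^2/\Phi.
\end{equation}

We claim that there is $\epsilon=\epsilon(\kappa,n_1)>0$ such that
\begin{equation}\label{eq:low}
\Nm_0^{1,\rho}\bigl((F(\opL)-F(-\Delta_x))P_\rho\bigr)\lesssim(\Phi/\rho^2)^\epsilon\qquad(\rho^2\gtrsim\Phi).
\end{equation}
Let $\zeta=1-it$ and $\gamma_\sigma=g_{1+\sigma\zeta}(\cdot-x')$ for $\sigma\in[0,1]$. Then $|\gamma_\sigma(x)|\le e^{-|x-x'|^2/(16|\zeta|^2)}$, so $\int V|\gamma_\sigma|^2\lesssim|\zeta|^D\Phi$. For $v\in L^2$, Duhamel's formula gives
\[
\langle e^{-\zeta\opH_0}\gamma_0-e^{-\zeta\opH_\tau}\gamma_0,v\rangle=\zeta\int_0^1\bigl\langle(\tau V)^{1/2}\gamma_\sigma,(\tau V)^{1/2}e^{-(1-\sigma)\bar\zeta\opH_\tau}v\bigr\rangle\,d\sigma.
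\]
Since $\tau V\le\opH_\tau$, the second entry has norm at most $(1-\sigma)^{-1/2}\|v\|_2$. Together with \eqref{eq:ends}, this shows that, for $\tau\Phi\lesssim1$,
\[
\|e^{-\zeta\opH_\tau}k_\tau(\cdot,x')-e^{-\zeta\opH_0}\gamma_0\|_2\lesssim\min\{1,|\zeta|^{1+D/2}(\tau\Phi)^{1/2}\}\le|\zeta|^{1/2}(\tau\Phi)^\epsilon,
\]
with $\epsilon=1/(4+2D)$. Insert this in \eqref{eq:subord}. As $s>1$, we have $\int|\hat G(t)||\zeta|^{1/2}\,dt\lesssim1$, and \eqref{eq:low} follows.

Choose $n/2<a'<a<s$. By Theorems \ref{thm:weighted}(iii) and \ref{thm:averaging}, the operators in \eqref{eq:high} and \eqref{eq:low} satisfy $\Nm_a^{1,\rho}\lesssim1$. So, by \eqref{eq:holder}, their kernels have $L^1$ norm in $z$ at most $C\Nm_{a'}\lesssim\Nm_0^{1-a'/a}$. On the set of $z'$ where $4^{k_0}\le\Phi(x',1)<4^{k_0+1}$, we use the decomposition
\[
F(\opL)=\sum_{k<k_0}F(\opL)P_{2^k}+F(-\Delta_x)P_{\ge2^{k_0}}+\sum_{k\ge k_0}(F(\opL)-F(-\Delta_x))P_{2^k}.
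\]
By \eqref{eq:high} and \eqref{eq:low}, the $L^1$ norms of the kernels in the two sums decay geometrically in $|k-k_0|$. The middle term is a convolution operator with kernel of $L^1$ norm $O(1)$, because $s>n_1/2$. This proves Proposition \ref{prp:hyp}(ii), and with it Theorem \ref{thm:B}. The statement on Bochner--Riesz means follows since $(1-\lambda)_+^\gamma$ is locally in $L^2_s$ for $s<\gamma+1/2$. \qed

\section{Sharpness}\label{s:sharp}

\subsection{Transplantation}\label{ss:transplant}
Let $x_0$ be a Lebesgue point of $V$ with $V(x_0)>0$. Then $V(x_0+r\cdot)/V(x_0)\to1$ in $L^1_\loc$ as $r\to0$. By \eqref{eq:scaling} and Lemma \ref{lem:limit},
\[
\|\mm(-\Delta_{\RR^n})\|\le\sup_{t>0}\|\mm(t\opL)\|
\]
for the $L^p\to L^p$ and the weak type norms; this is the argument of \cite{KST}. So the thresholds in Theorems \ref{thm:A} and \ref{thm:B} cannot be lowered, since they are optimal for the Laplacian on $\RR^n$.

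From now on $n_1=n_2=1$. Take a sequence of nonnegative test functions which is dense in the nonnegative cone of $L^1_\loc(\RR)$, and in which each term occurs infinitely often. Let $V_*$ be the sum of translates of these functions, separated by gaps that tend to infinity. Then $V_*$ is smooth and its translates are dense in that cone. By Lemma \ref{lem:limit},
\[
\|\mm(\opL_V)\|_{L^p\to L^p}\le\|\mm(\opL_{V_*})\|_{L^p\to L^p}\quad\text{for every }V.
\]
So, in proving Theorem \ref{thm:C}(i), we are free to let $V$ depend on the multiplier.

\subsection{A resonator}
We construct a potential that traps waves of frequency $k\approx1$ for a long time, for a whole interval of values of $\xi$.

\begin{lem}\label{lem:resonator}
For each $\epsilon\in(0,1/2)$ there is $\delta\in(0,1/20)$ with the following property. Let $N\ge1$, $M=4^N$ and $L=N\pi+1$. There is an even bounded $V\ge0$, equal to $0$ on $[-1,1]$ and to $1/2$ off $[-L,L]$, such that the solution $u=u(x;k,\xi)$ of
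\[
-u''+\xi^2Vu=k^2u,\qquad u(0)=0,\quad u'(0)=kM^{1/2},
\]
satisfies
\[
|u(L)|+|u'(L)|\lesssim M^\epsilon,\qquad\sup_{[0,L]}|u|\lesssim M
\]
for all complex $k,\xi$ with $|k-1|\le\delta/M$ and $|\xi-1|\le\delta$.
\end{lem}

\begin{proof}
Let $\mu_j=2^{N-j}$. On $(0,L)$, first replace $V$ by the measure with masses $\mu_j^{-2}$ at $(j+\frac12)\pi$ and $\mu_j^2$ at $(j+1)\pi$, for $0\le j<N$. Put
\[
\mathbf R_k=\begin{pmatrix}\cos\frac{k\pi}2&\sin\frac{k\pi}2\\-\sin\frac{k\pi}2&\cos\frac{k\pi}2\end{pmatrix},\qquad\mathbf S(c)=\begin{pmatrix}1&0\\c&1\end{pmatrix},\qquad\mathbf D_\mu=\diag(\mu^{-1},\mu).
\]
The transfer matrix for the vector $(u,u'/k)$ across $(j\pi,(j+1)\pi]$ is
\[
\mathbf T_j=\mathbf S(c\mu_j^2)\,\mathbf R_k\,\mathbf S(c\mu_j^{-2})\,\mathbf R_k,\qquad c=\xi^2/k.
\]
Now $\mathbf D_\mu^{-1}\mathbf S(c\mu^2)\mathbf D_\mu=\mathbf S(c)$, and $\mathbf D_\mu\mathbf R_k\mathbf D_\mu=\mathbf R_1+O(\delta)$ if $M^{-1}\le\mu^2\le M$. Therefore
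\[
\mathbf D_{\mu_{j+1}}^{-1}\mathbf T_j\mathbf D_{\mu_j}=\mathbf D_2(\mathbf S(1)\mathbf R_1)^2+O(\delta)=\begin{pmatrix}-1/2&1/2\\-2&0\end{pmatrix}+O(\delta).
\]
The last matrix has determinant $1$ and trace $-1/2$, so it is an isometry for some norm on $\CC^2$. The initial vector is $\mathbf D_{\mu_0}(0,1)^{\mathrm t}$. Hence, just after $j\pi$, the vector $(u,u'/k)$ is $\mathbf D_{\mu_j}$ applied to a vector of size $O((1+C\delta)^j)$. This size is $O(M^\epsilon)$ if $\delta$ is small. As $\mu_N=1$ and $\mu_j\le M^{1/2}$, both bounds follow.

Finally, replace the point masses by narrow bumps of the same mass. As their width tends to zero, $u|_{[0,L]}$ and $u'(L)$ converge, uniformly on the compact set of parameters considered. So the bounds persist.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}(i)}
By duality we may assume $p\ge2$. Fix $\epsilon$, let $N$ be large, and take $V$ and $u$ from Lemma \ref{lem:resonator}. Constants may depend on $\epsilon$ but not on $N$. The function $u$ is odd in $x$, equals $M^{1/2}\sin kx$ on $[-1,1]$, and for $x\ge L$ has the form
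\[
u=\sum_\pm c_\pm(k,\xi)\,e^{\pm i\omega(x-L)},\qquad\omega=(k^2-\xi^2/2)^{1/2}.
\]
By Cauchy's inequalities, for $|k-1|\le\delta/(2M)$ and $|\xi-1|\le\delta/2$,
\begin{equation}\label{eq:symbols}
\partial_k^i\partial_\xi^jc_\pm=O(M^{i+\epsilon}),\qquad\partial_k^i\partial_\xi^ju=O(M^{i+1})\text{ on }[-L,L].
\end{equation}
Take a nonzero $b\ge0$ in $C_c^\infty((-\delta/2,\delta/2))$, and define
\[
f_t(x,y)=M\iint e^{itk+i\xi y}\,b(M(k-1))\,b(\xi-1)\,u(x;k,\xi)\,dk\,d\xi.
\]
Then $\Re f_0\gtrsim M^{1/2}$ on $[1/2,1]\times[0,1/2]$, so $\|f_0\|_p\gtrsim M^{1/2}$.

Let $t=M^{1+\epsilon}$. For $|x|\le L$, each integration by parts in $k$ gains a factor $M^{-\epsilon}$, by \eqref{eq:symbols}. Integrating by parts also in $\xi$, we get $|f_t|\lesssim M^{-1}(1+|y|)^{-2}$ there. For $x\ge L$, the phases are $tk\pm\omega(x-L)+\xi y$, and
\[
1\le\partial_k\omega\le2,\qquad|\partial_\xi^2\omega|=k^2/(2\omega^3)\simeq1.
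\]
If $x-L\le t/4$, integration by parts in $k$ again gives $|f_t|\lesssim M^{-1}$. If $x-L\ge t/4$, van der Corput's lemma in $\xi$ gives $|f_t|\lesssim M^\epsilon t^{-1/2}$. Thus $\|f_t\|_\infty\lesssim M^{\epsilon-1/2}$. Plancherel's theorem in the variables $(\omega,\xi)$ gives $\|f_t\|_2\lesssim M^{\epsilon+1/2}$. Consequently
\[
\|f_t\|_p\lesssim M^{\epsilon-1/2+2/p}.
\]

Choose $\tilde b\in C_c^\infty((-\delta,\delta))$ equal to $1$ on $\supp b$, and let $\mm(k^2)=e^{-itk}\,\tilde b(M(k-1))$ for $k>0$. Then $\|\mm\|_{L^q_s}\lesssim t^sM^{-1/q}$, and $\mm(\opL)f_t=f_0$. To justify the last identity, fix $\xi$ and let $Wa=\int a(k)u(\cdot;k,\xi)\,dk$ for $a$ supported in $|k-1|\le\delta/M$. The map $W$ is bounded from $L^2$ to $L^2$, and $\opH_{\xi^2}Wa=W(k^2a)$. So $F(\opH_{\xi^2})Wa=W(F(k^2)a)$ for resolvent functions $F$, and hence for all $F\in C_0(\RR)$.

The assumed estimate for $\opL_{V_*}$ now implies $M^{1-2/p-\epsilon}\lesssim M^{(1+\epsilon)s-1/q}$. Letting $N\to\infty$ and then $\epsilon\to0$, we obtain $s\ge1-2/p+1/q$. \qed

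\subsection{Proof of Theorem \ref{thm:C}(ii)}
If $V=e^{2x}$, then $e^{x/2}\opL e^{-x/2}=-\Delta_{\mathbb H}-1/4$, where $\Delta_{\mathbb H}$ is the Laplacian of the hyperbolic metric $dx^2+e^{-2x}dy^2$. So $K=\Kern_{\mm(\opL)}(\cdot,0)$ has the form $K(x,y)=e^{-x/2}k(r)$, with $\cosh r=\cosh x+e^{-x}y^2/2$. As $\mm(\opL)$ is a convolution operator on the $ax+b$ group, its $L^1$ norm is $\|K\|_1$, which we may assume finite. Put $b_r(x)=\sqrt2(\cosh r-\cosh x)^{-1/2}\chr_{|x|<r}$. A change of variables gives
\begin{gather*}
\|K\|_1=\int_0^\infty|k(r)|\,\|b_r\|_1\sinh r\,dr,\\
K_0(x):=\int K(x,y)\,dy=\int_0^\infty k(r)\,b_r(x)\sinh r\,dr.
\end{gather*}
Letting $\xi\to0$ as in Lemma \ref{lem:limit} shows that $K_0$ is the convolution kernel of $\mm(-\partial_x^2)$. Since $b_r$ increases on $[0,r)$, for $r\ge2$ we have
\[
\int_0^\infty(1+x)|b_r(x+1)-b_r(x)|\,dx\le2(1+r)\int_{r-1}^rb_r\lesssim re^{-r/2}\lesssim\|b_r\|_1.
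\]
For $r\le2$ the inequality between the two ends is trivial. Therefore
\[
\|K\|_1\gtrsim\int_0^\infty(1+x)|K_0(x+1)-K_0(x)|\,dx.
\]
Take $\mm(\lambda)=e^{it\lambda}\chi(\lambda)$ with $t$ large. By stationary phase, $|K_0(x+1)-K_0(x)|\simeq t^{-1/2}$ on an interval of length $\simeq t$ on which $x\simeq t$. So $\|K\|_1\gtrsim t^{3/2}$, whereas $\|\mm\|_{L^\infty_s}\lesssim t^s$. \qed

\end{document}
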